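\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textwidth=16cm, textheight=24cm]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}{CLAIM}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}

\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Apolar}{Apolar}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\def\CC{\mathbb{C}}
\def\HH{\mathcal{H}}
\def\ZZ{\mathcal{Z}}
\def\cC{\mathcal{C}}
\def\fa{\mathfrak{a}}

\begin{document}

\title{The Gorenstein locus of the Hilbert scheme of points can be disconnected}
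\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hilbert scheme of $d$ points on $\mathbb{A}^n$ is connected. We prove that this fails for its Gorenstein locus. For every sufficiently large $n$ there is a $d$ for which this locus has at least $\exp(d^{1-o(1)})$ connected components. As a consequence, the complement of one cactus variety of a Veronese variety in the next one can be disconnected. Our main tool is a criterion for a form to give a connected component via apolarity, which we verify for a sparse random form.
\end{abstract}

\section{Introduction}

Let $V$ be an $n$-dimensional $\CC$-vector space, regarded as $\mathbb{A}^n$. Let $\HH_d(V)$ be the open subscheme of the Hilbert scheme of $d$ points on $V$ which parameterizes Gorenstein subschemes.

Hartshorne proved that Hilbert schemes of projective spaces are connected~\cite{Ha}. For points, on $\mathbb{P}^n$ or on $\mathbb{A}^n$, the reason is that every ideal degenerates to a monomial one, and monomial ideals are smoothable. Monomial ideals are rarely Gorenstein, so this argument leaves open whether a Gorenstein scheme can be joined to a set of reduced points through Gorenstein schemes.

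In all cases known so far it can. The locus $\HH_d(V)$ is irreducible if $n\leq 3$ or $d\leq 13$, see~\cite{BB, CJN}. The first reducible case, $d=14$ and $n=6$, was described by Jelisiejew~\cite{J18}. Its two components meet along a vector bundle over an open part of the Iliev--Ranestad divisor, so it is connected. The locus is also connected whenever $n\geq d-1$, because every Gorenstein algebra degenerates to the apolar algebra of a quadric~\cite{CN, HJNY}. On the other hand, it can be non-reduced~\cite{Os}, and multigraded Hilbert schemes can be disconnected~\cite{Sa, CR}. As far as we know, no disconnected $\HH_d(V)$ has been found. We show that there is one in every sufficiently large dimension.

For a form $F$ with apolar algebra $\Apolar(F)$ of degree $d$, put
\[
\ZZ_F=\{[Z]\in \HH_d(V)\ |\ Z \text{ is supported at one point and } \gr H^0(Z,\mathcal{O}_Z)\simeq \Apolar(F)\}.
\]

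\begin{thm}[disconnectedness of the Gorenstein locus]\label{thm:main}
For every sufficiently large $n$ there is an integer $d=d(n)$ such that the following hold.
\begin{enumerate}
\item There is a form $F$, with all coefficients $0$ or $1$, such that $\ZZ_F$ is a connected component of $\HH_d(V)$. This component contains no smoothable scheme. In particular $\HH_d(V)$ is disconnected.
\item The number of connected components of $\HH_d(V)$ of this kind is at least $\exp(d^{1-o(1)})$ as $n\to\infty$.
\item The same is true with $\mathbb{P}^n$ in place of $\mathbb{A}^n$.
\end{enumerate}
\end{thm}

The Gorenstein locus governs the cactus varieties $\mathfrak{K}_d$ of Veronese varieties~\cite{BB}, and we obtain the following consequence.

\begin{cor}\label{cor:cactus}
Let $n$, $d$ be as above and let $D\geq 2d$. For the $D$-th Veronese embedding of $\mathbb{P}^n$, the set $\mathfrak{K}_d\setminus\mathfrak{K}_{d-1}$ of forms whose middle catalecticant has rank exactly $d$ is disconnected.
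\end{cor}

That $\ZZ_F$ is open follows from a tangent space computation, by the method of Iarrobino--Emsalem~\cite{IE} and Jelisiejew~\cite{J19}. The new difficulty is to make it closed. It is not enough to control the degenerations of $F$, since the Hilbert function may jump inside the Gorenstein locus, as in the family $(x^2-ty,\,y^2)$. We exclude such jumps by requiring that $\Apolar(F)$ be almost compressed and that $F$ satisfy a strong stability condition (Proposition~\ref{prop:criterion}).

We therefore need a form whose annihilator is very small up to the middle degree, but still large enough to make the form rigid. We construct one at random in Section~\ref{sec:construction}. Its three required properties are stated as Claims and proved in Section~\ref{sec:analysis}.

\section{Preliminaries on finite Gorenstein schemes}

Throughout, $n$ is large, $r$ is an odd integer with $n^{1/10}\leq r\leq 2n^{1/10}$, and
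\[
\sigma=9r=2k+1.
\]
Asymptotic notation refers to $n\to\infty$. We fix a basis of $V^*$, whose elements we call \emph{variables} and denote by $x,y,z$. Let $S=\Sym V^*$ and $N_j=\dim S_j$. Since $k^2=o(n)$, we have $N_j=(1+o(1))n^j/j!$ for $j\leq\sigma$.

\subsection{Macaulay's inverse systems}

We refer to~\cite{IK} and~\cite[Section~2]{J18}. A \emph{form} of degree $\sigma$ is a linear functional on $S_\sigma$. A \emph{polynomial} of degree at most $\sigma$ is a functional $f$ on $S$ which vanishes in degrees above $\sigma$; its restriction to $S_\sigma$ is $f_\sigma$. We put $\Ann(f)=\{p\ |\ f(pS)=0\}$ and $\Apolar(f)=S/\Ann(f)$. If $f_\sigma\neq0$, then $\gr\Apolar(f)$ surjects onto $\Apolar(f_\sigma)$.

For a form $F$ of degree $\sigma$, let $\Cat(F)$ be the pairing $S_k\times S_{k+1}\to\CC$, $(p,q)\mapsto F(pq)$, and let
\[
\Delta(F)=\sum_{j\leq k}\dim\Ann(F)_j .
\]
By symmetry of the Hilbert function, $\Apolar(F)$ has degree $d=2\sum_{j\leq k}N_j-2\Delta(F)$.

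\begin{lem}\label{lem:top}
If $f$ is a polynomial of degree at most $\sigma$ and $\Apolar(f)$ has this degree $d$, then
$\rk\Cat(f_\sigma)\geq N_k-2\Delta(F)$.
\end{lem}
\begin{proof}
The matrix $(f(pq))$, indexed by monomials, has rank $d$. Delete the rows of degree less than $k$ and the columns of degree at most $k$. All nonzero entries that remain lie in $\Cat(f_\sigma)$. Hence
$d\leq\sum_{j<k}N_j+\sum_{j\leq k}N_j+\rk\Cat(f_\sigma)$.
\end{proof}

\subsection{Isolated forms}

A vector $\lambda\in\mathbb{Z}^n$ assigns a weight $\lambda(m)$ to each monomial $m$. Let $U_\lambda$ be the set of monomials of degree $\sigma$ and positive weight. We call $U_\lambda$ \emph{large} if $|U_\lambda|\geq n^{-3}N_\sigma$.

\begin{defn}
Let $F$ be a form of degree $\sigma$, let $I=\Ann(F)$ and $A=S/I$. We call $F$ \emph{isolated} if
\begin{itemize}
\item[(I1)] $\Delta(F)\leq N_k/n$;
\item[(I2)] for every $g\in\GL_n$, the form $F\circ g$ does not vanish identically on any large $U_\lambda$;
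\item[(I3)] every homogeneous $S$-linear map $I\to A$ of degree at most $0$ is induced by a derivation of $S$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:criterion}
If $F$ is isolated, then $\ZZ_F$ is a connected component of $\HH_d(V)$.
\end{prop}
\begin{proof}
The set $\ZZ_F$ is invariant under the affine group of $V$. After an affine change of coordinates, each of its points degenerates to $[A]$ under dilation. So $\ZZ_F$ is connected, and it is open as soon as it contains a neighborhood of $[A]$.

\emph{Openness.} We follow~\cite{J19}. The barycenter splits the Hilbert scheme as $V\times H$. By (I3), the tangent space to $H$ at $[A]$ is $\Hom(I,A)_{\geq0}$. Take a dilation-invariant affine neighborhood $\Spec R\subset H$ of $[A]$, graded so that the cotangent weights are nonnegative. The elements of $R$ of negative degree lie in all powers of the maximal ideal of $[A]$, so the ideal they generate vanishes near $[A]$. Hence every $[Z]\in H$ near $[A]$ has a limit under the expanding dilation, and this limit is near $[A]$. The existence of the limit means that $Z$ is supported at the origin, and the limit is its tangent cone. The locus of homogeneous ideals has tangent space $\Hom(I,A)_0$ at $[A]$. By (I3) this is the tangent space to the $\GL_n$-orbit, so the orbit is open in that locus. Thus $[Z]\in\ZZ_F$.

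\emph{Closedness.} Consider a family of Gorenstein subschemes over $O=\CC[[t]]$ with generic point in $\ZZ_F$. Translate it so that it is supported at the origin. By relative apolarity~\cite[Section~2.2]{J18}, it is the apolar family of a polynomial $f$ with coefficients in $O$, and its special fiber is $\Apolar(\bar f)$, where the bar denotes reduction modulo $t$. The degree of $f$ is $\sigma$. After a finite base change, $f_\sigma=F\circ g$ with $g\in\GL_n(\CC((t)))$.

As in the proof of the Hilbert--Mumford criterion, write $g$ as a diagonal matrix of powers of $t$, multiplied on both sides by elements of $\GL_n(O)$. After a change of coordinates over $O$ we get $v\in\GL_n(O)$ and $\lambda\in\mathbb{Z}^n$ such that
\[
f_\sigma(m)=t^{-\lambda(m)}(F\circ v)(m)\qquad\text{for all monomials } m\in S_\sigma .
\]
Therefore $\bar f_\sigma$ vanishes on monomials of negative weight, and $F\circ\bar v$ vanishes on $U_\lambda$. By Lemma~\ref{lem:top} and (I1),
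\begin{equation}\label{eq:rank}
\rk\Cat(\bar f_\sigma)\geq(1-2/n)N_k .
\end{equation}

Suppose that two variables $x,y$ have different weights, and put $\eta=k/(4n)$. At least $2\eta N_k$ monomials of degree $k$ are divisible by $x$ and not by $y$, and exchanging $x$ with $y$ changes their weight. So for each number $\tau$, at least $2\eta N_k$ monomials of degree $k$ have weight different from $\tau$. Let $\tau$ be minimal such that at least $\eta N_k$ of them have weight at most $\tau$. Then at least $\eta N_k$ have weight greater than $\tau$.

By~\eqref{eq:rank}, the rows of $\Cat(\bar f_\sigma)$ of weight at most $\tau$ span a space of dimension at least $\eta N_k/2$. Their nonzero entries lie in columns of weight at least $-\tau$, so there are at least $\eta N_k/2$ such columns. Multiply these by the rows of weight greater than $\tau$. The products lie in $U_\lambda$, and each arises at most $\binom{\sigma}{k}$ times. Hence
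\[
|U_\lambda|\geq \frac{\eta^2N_k^2}{2\binom{\sigma}{k}}=(1+o(1))\frac{\eta^2(k+1)}{2n}N_\sigma\geq n^{-3}N_\sigma,
\]
which contradicts (I2).

So all variables have the same weight. As $\bar f_\sigma\neq0$, this weight is zero and $\bar f_\sigma=F\circ\bar v$. The surjection $\gr\Apolar(\bar f)\to\Apolar(\bar f_\sigma)$ is a map of algebras of degree $d$, hence an isomorphism. So the special fiber lies in $\ZZ_F$.
\end{proof}

\subsection{Two counting tools}

The first tool is the Chernoff bound for adapted sequences.

\begin{lem}[{\cite{Fr}}]\label{lem:chernoff}
Let $Y_1,Y_2,\ldots$ be finitely many random variables with values in $[0,D]$, adapted to a filtration. Let $Y$ be their sum, and let $Y'$ be the sum of their conditional expectations given the preceding step. For every $\mu>0$, each of the events $\{Y\geq2\mu,\ Y'\leq\mu\}$ and $\{Y\leq\mu/2,\ Y'\geq\mu\}$ has probability at most $\exp(-\mu/(8D))$.
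\end{lem}

\begin{lem}\label{lem:bezout}
Let $F_0,\ldots,F_K$ be forms of degree $\sigma$ and put $F_\varepsilon=F_0+\sum_{i\geq 1}\varepsilon_iF_i$. Let $U$ be a set of monomials of degree $\sigma$ and let $\psi\colon U\to\CC$. Suppose that for every $g\in\GL_n$ the restrictions to $U$ of $F_1\circ g,\ldots,F_K\circ g$ span a space of dimension at least $R$. Then the number of $\varepsilon\in\{0,1\}^K$ such that $(F_\varepsilon\circ g)|_U=\psi$ for some $g$ is at most
$2^{K-R}(2\sigma(K+1))^{n^2}$.
\end{lem}
\begin{proof}
The solutions $(g,\varepsilon)\in\GL_n\times\mathbb{A}^K$ form a set of dimension at most $n^2+K-R$. Embed $\mathbb{P}^{n^2}\times\mathbb{P}^K$ by $\mathcal{O}(\sigma,1)$. The equations become linear, so by B\'ezout's inequality~\cite[Example~12.3.1]{Fu} the degrees of the irreducible components add up to at most $\binom{n^2+K}{K}\sigma^{n^2}\leq(\sigma(K+1))^{n^2}$.

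On an irreducible set of dimension $s$ and degree $\delta$, at most $2^s\delta$ vectors $\varepsilon\in\{0,1\}^K$ occur. This is clear if $\varepsilon$ is constant. Otherwise choose a nonconstant $\varepsilon_i$ and apply induction to the hyperplane sections $\varepsilon_i=0$ and $\varepsilon_i=1$.
\end{proof}

\section{A sparse random form}\label{sec:construction}

Roughly, our form is $\sum_tC_tC_{t+1}\cdots C_{t+r-1}$, for a long random sequence of monomials $C_t$ of degree nine. Its length is chosen so that almost all monomials of degree $k$, but not all, divide a term. Rare marked stretches of the sequence produce relations of bounded degree, which we use to compare deformations at distant places.

A set of monomials \emph{covers} a monomial $b$ if it contains a multiple of $b$. The \emph{excess} of a monomial is its degree minus the number of its variables. Its \emph{heavy part} is obtained by deleting the variables of exponent one. A monomial is \emph{typical} if its heavy part has degree at most $9$. Other monomials have excess at least $5$, so in each degree $j\leq\sigma$ they form a fraction $O((\sigma^2/n)^5)=O(n^{-4})$ of all monomials. Put
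\[
\ell=\lfloor\sqrt k\rfloor,\qquad \Lambda=(\log n)^2,\qquad
\rho_0=\frac{\sigma(\sigma-1)\cdots(\sigma-k+1)}{n^k},\qquad \rho=r\rho_0,\qquad M=\lceil\Lambda/\rho\rceil .
\]
Then $n^{0.8k}\leq M\leq n^{0.95k}$.

\subsection{Tags, patterns and windows}

We use two kinds of linear ideals $\fa$. The first is $(x)$, with $\supp\fa=\{x\}$. The second is $\fa_\Sigma=(x-y\ |\ x,y\in\Sigma)$, where $\supp\fa=\Sigma$ is a set of between $2$ and $18$ variables. A \emph{class} modulo $\fa$ is the set of all monomials with a given nonzero image in $S/\fa$. Modulo $(x)$ it is a single monomial coprime to $x$. Modulo $\fa_\Sigma$ it is a monomial in the other variables times the set of all monomials of a given degree in $\Sigma$.

For each $\fa$ we fix $k$ pairwise coprime monomials, called its \emph{tags}. Each tag is a product $z_1^2\cdots z_{100}^2$ of squares of distinct variables outside $\supp\fa$, and any two tags, of the same or of different ideals, share at most $50$ variables. The tags can be chosen greedily, since there are at most $n^{19}$ of them and the last condition excludes a fraction $O(n^{-50})$ of the candidates for each earlier tag.

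A \emph{pattern} is one of the following. Each comes with a list of at most $111$ \emph{seeds}.
\begin{itemize}
\item An \emph{untagged} pattern is a monomial $c$ of degree at most $9$ which equals its heavy part; $c=1$ is allowed. Its seeds are its factors $x^a$, one for each variable.
\item A \emph{tagged} pattern is a triple $(\fa,T,\kappa)$. Here $T=z_1^2\cdots z_{100}^2$ is a tag of $\fa$, and $\kappa$ is a class modulo $\fa$ of degree at most $11$, coprime to $T$. Its degree in each variable, and its total degree in $\supp\fa$, are at most $9$. The seeds are $z_1^2$, then the factors of $\kappa$, then $z_2^2,\ldots,z_{100}^2$. The factors of $\kappa$ are its powers $x^a$ with $x\notin\supp\fa$ and, if $\kappa$ has degree $a>0$ in $\Sigma$, the set of all monomials of degree $a$ in $\Sigma$. We call this last seed \emph{wide}.
\end{itemize}
The variables of a pattern are those of its seeds, together with $\supp\fa$. There are at most $n^{30}$ tagged patterns. We give each tagged pattern probability $n^{-1000}$ and each untagged $c\neq1$ probability $(k/n)^{\deg c}$. These add up to $O(k^2/n)$, and the remaining probability goes to $c=1$.

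\begin{construction}
We build a sequence of \emph{cells}, divided into $M$ consecutive \emph{blocks} of $10r$ cells. For each block in turn, choose a pattern independently and put its seeds, in order, into the cells $5r+1,5r+2,\ldots$ of the block. Then go from left to right and complete every cell to degree nine by multiplying by variables, called \emph{fillers}. Each filler is chosen uniformly among the variables which have not yet occurred in the block and do not belong to its pattern. In the first $4r$ cells we also exclude the variables of the last $4r$ cells of the previous block. Thus a cell is a set of $O(1)$ monomials of degree nine, and a single monomial unless its seed is wide.

A \emph{window} is the product of $r$ consecutive cells. It is a set of monomials of degree $\sigma$. A window is \emph{central} if it contains the cells $5r,\ldots,5r+112$ of a block.

In an untagged block we finally draw a \emph{spare} cell of nine further fillers. Its product with the cells $5r,\ldots,6r-2$ is a single monomial, the \emph{leaf} of the block. We regard the spare cell as the last cell of the leaf. We toss a fair coin, and on heads we count the leaf as one more (non-central) window.

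Let $E$ be the union of all windows. Define the form $F$ by $F(m)=1$ for $m\in E$ and $F(m)=0$ for all other monomials. Let $I=\Ann(F)$ and $A=S/I$.
\end{construction}

A monomial lies in $I$ if and only if $E$ does not cover it. Elements of $E$ have excess at most $110$. Two cells have no variable in common if they lie in one block or at distance at most $4r$. The purpose of tags is the following.

\begin{lem}\label{lem:tags}
If $T$ is a tag of $\fa$, then $T\fa\subset I$.
\end{lem}
\begin{proof}
Let a window cover $T$. A monomial of $E$ has at most five repeated variables outside the tag of its block, and other tags share at most $50$ variables with $T$. So the window meets a block with tag $T$ and contains its first and last seed. It therefore lies in that block and contains all its seeds. Hence it either involves no variable of $\supp\fa$, or contains the wide cell. So for every monomial $q$ we have $Txq\notin E$ if $\fa=(x)$, and $Txq\in E\iff Tyq\in E$ if $\fa=\fa_\Sigma$ and $x,y\in\Sigma$.
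\end{proof}

\begin{remark}\label{rem:boundary}
Suppose that no variable of $b$ occurs in the last $r$ cells of block $t$. If a window that meets both blocks $t$ and $t+1$ covers $b$, then so does the first window of block $t+1$. The symmetric statement holds at the beginning of a block.
\end{remark}

\subsection{Basic estimates}

At each step only $O(k)$ variables are excluded. So, given the patterns, the probability that $j=O(k)$ prescribed future places receive prescribed fillers is at most $(1+o(1))n^{-j}$. Conversely, suppose that the places lie in the next block, beyond its first $4r$ cells, and that the prescribed variables are distinct and not in its pattern. Then this probability is at least $(1-o(1))n^{-j}$. This remains true if the other fillers of the block must avoid $O(k)$ given variables.

\begin{lem}\label{lem:cover}
Condition on the first $t$ blocks, and fix the position of a window lying entirely in later blocks. This window covers a given monomial of degree $k$ with probability $O(\rho_0)$, and one of degree $k+1$ with probability $O(\rho_0k/n)$. For two coprime monomials and two such positions, possibly equal, the probability that both are covered is bounded by the product of these estimates.
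\end{lem}
\begin{proof}
Let $b$ be the monomial and condition on the patterns. Let $b_1$ be the part of $b$ in the variables of the seeds of the window. It must be covered by the product of the seeds, and $b/b_1$ must occupy filler places. The latter has probability
$O\bigl(\rho_0(k/n)^{\deg b-k}(n/k)^{\deg b_1}\bigr)$.
It remains to average $(n/k)^{\deg b_1}$ over the patterns. Tagged patterns contribute at most $n^{30-1000+211}$. Untagged ones contribute nothing if $b$ has more than four repeated variables. Otherwise they contribute at most
\[
\prod_x\Bigl(1+\sum_{a=2}^9(k/n)^{a-\min(a,b_x)}\Bigr)=O(1)\,(1+O(k/n))^{O(k)}(1+O(k^2/n^2))^{n}=O(1),
\]
where $b_x$ is the exponent of $x$ in $b$. Two coprime monomials occupy disjoint places, and the same average applies to their product.
\end{proof}

We say that a statement holds \emph{with high probability} if its probability tends to $1$.

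\begin{lem}\label{lem:separation}
With high probability the following hold.
\begin{enumerate}
\item If two windows or leaves have no cell in common, then a monomial of one and a monomial of the other have no common divisor of degree above $\sigma-100\ell$.
\item Every tagged pattern occurs, and at most $n^{-900}M$ blocks are tagged.
\end{enumerate}
\end{lem}
\begin{proof}
If Point 1 fails for two positions, then $\sigma-100\ell-O(1)$ fillers of the later window are among the $\sigma+O(1)$ variables of the earlier one; here we ignore spare cells. This has probability at most $n^{O(\ell)}\sigma!/n^\sigma$. There are at most $n^{O(1)}\rho_0^{-2}$ pairs of positions. The product of these numbers is at most $n^{O(\ell)}(k+1)!^2/\sigma!=n^{O(\ell)}4^{-k}=o(1)$. Point 2 holds because the patterns are independent and $M\geq n^{0.8k}$.
\end{proof}

\section{Analysis of the component $\ZZ_F$}\label{sec:analysis}

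We show that $F$ is isolated with high probability.

\paragraph{First, we bound the annihilator in low degrees.}

\begin{claim}\label{claim:one}
With high probability $F$ satisfies {\rm(I1)}.
\end{claim}
\begin{proof}
Call $u$ a \emph{private cofactor} of a monomial $b\in S_k$ if $bu$ is the only multiple of $u$ in $E$. If $b$ has a private cofactor, then $b$ occurs in no element of $I_k$. So $\dim I_k$ is at most the number of $b$ without one.

Let $b$ be typical, with heavy part $c$. Say that a block \emph{serves} $b$ if the following hold:
\begin{itemize}
\item its pattern is $c$;
\item one of its central windows equals $bu$, where $b$ has exactly one variable in the first cell of the window and none in the last;
\item no window ending before this block covers $u$.
\end{itemize}
For each of the $r-O(1)$ central windows, the first two conditions have probability $\Omega(\rho_0)$ given the past, and these events are disjoint. The cofactor $u$ consists of $k+1$ fillers and there are $O(rM)$ earlier monomials. So the third condition removes only a fraction $O(rM\rho_0k/n)=O(\Lambda k/n)$ of this probability. Thus each block serves $b$ with conditional probability $\Omega(\rho)$.

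The monomial $u$ meets both end cells of its window, so no other window of the block covers it. By Remark~\ref{rem:boundary}, it is private unless a window lying entirely in later blocks covers it.

Let $u_1$ come from the first block that serves $b$. Let $u_2$ come from the next one that serves $b$ and contains no variable of $u_1$. Both exist except with probability $e^{-\Omega(\Lambda)}$. If neither is private, then either $u_1$ is covered between the two blocks and $u_2$ afterwards, or both are covered after the second block. By Lemma~\ref{lem:cover}, each possibility has probability $O(\Lambda^2k^2/n^2)$.

Adding the monomials which are not typical, we find that the expectation of $\dim I_k$ is $O(n^{-1.7}N_k)$. So with high probability $\Delta(F)\leq(k+1)\dim I_k\leq N_k/n$.
\end{proof}

\paragraph{Next, we use the leaves to prove stability.}

\begin{claim}\label{claim:two}
With high probability $F$ satisfies {\rm(I2)}.
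\end{claim}
\begin{proof}
Given the past, a block is untagged with a prescribed typical leaf with probability $\Omega(1/N_\sigma)$. So it has a leaf in a given large $U_\lambda$ with probability $\Omega(n^{-3})$. The sets $U_\lambda$ are determined by the signs of $N_\sigma$ linear functions on $\mathbb{R}^n$, so there are at most $(2N_\sigma+1)^n\leq e^{n^3}$ of them. By Lemma~\ref{lem:chernoff}, with high probability every large $U_\lambda$ contains at least $R=n^{-4}M$ leaves.

Fix all cells so that this holds and the leaves $e_1,\ldots,e_K$ are distinct (Lemma~\ref{lem:separation}). Only the coins $\varepsilon\in\{0,1\}^K$ remain random, and $F=F_0+\sum\varepsilon_ie_i^*$, where $e_i^*$ takes the coefficient of $e_i$.

Let $U$ be large and $g\in\GL_n$. We show that the functionals $e_i^*$ have rank at least $R$ on the space $g\langle U\rangle$. The span $\langle U\rangle$ is stable under a Borel subgroup $B$ containing the diagonal torus. By the Bruhat decomposition, $g\langle U\rangle=\beta\langle\pi U\rangle$ with $\beta\in B$ and $\pi$ a permutation. The rank is unchanged when the torus acts on this space, and the closure of its torus orbit contains $\langle\pi U\rangle$. So the rank is at least the number of leaves in $\pi U$, which is again a large set.

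By Lemma~\ref{lem:bezout}, the probability that some $F\circ g$ vanishes on $U$ is at most $2^{-R}e^{n^3}$. Summing over $U$ gives $o(1)$.
\end{proof}

\paragraph{Now we produce test elements of degree $k$.}
Let $h$ be an absolute constant, large enough for the three uses in Claim~\ref{claim:three}. A \emph{situation} consists of the following data.
\begin{itemize}
\item An integer $0\leq a\leq11$ and a set $\cC$ of at most $h$ monomials of degree $a$.
\item At most $h$ tagged patterns $(\fa_i,T_i,\kappa_i)$, where $\deg\kappa_i\leq a$ and $T_i$ is coprime to the elements of $\cC$.
\item A squarefree monomial $P$ of degree at least $\sigma-25\ell$, which involves no variable of $\cC$ or of the patterns.
\item A monomial $m_0$ coprime to $P$, with $2k-a\leq\deg(m_0P)\leq\sigma+2$.
\end{itemize}
A monomial of $E$ is \emph{far} if at least $\ell$ variables of $P$ do not divide it.

\begin{lem}\label{lem:test}
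With high probability the following holds in every situation. There are a divisor $w$ of $P$ of degree $k-a$ and, for each $i$, a block $B_i$ with the $i$-th pattern and a central window $Q_i=w\kappa_iT_iv_i$ in it, such that
\begin{enumerate}
\item no far monomial is divisible by $m_0P/w$;
\item if a far monomial is divisible by $wc$ with $c\in\cC$, then it belongs to a window inside some $B_i$ with $c\in\kappa_i$;
\item every monomial of $E$ divisible by $T_iv_i$ or by $wv_i$ belongs to $Q_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L=\lfloor1.5^\ell\rfloor$. There are $n^{O(k)}$ situations. So it suffices to show, for a fixed situation, that the conclusion fails while Lemma~\ref{lem:separation} holds with probability $O(\Lambda\exp(-L^{1/3}))$.

\emph{Candidates.} Choose $L$ distinct divisors $w$ of $P$ of degree $k-a$ with the following property: a monomial which omits at least $\ell$ variables of $P$ is divisible by $w$ or by $P/w$ for at most $k$ of them. A random choice works. Indeed, a given divisor of $P$ omitting $\ell$ variables is divisible by a random $w$ or $P/w$ with probability at most $2\cdot0.6^\ell$, and $2^{\sigma+2}(2L\cdot0.6^\ell)^k=o(1)$.

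We expose the blocks in order. Each candidate $w$ has a list of $O(1)$ \emph{forbidden} monomials of degree at least $k$. At first these are $m_0P/w$ and the $wc$ with $c\in\cC$. A block \emph{hits} $w$ for the $i$-th pattern if the following hold.
\begin{itemize}
\item[(a)] It has this pattern, and all variables of $w$ are fillers of its first central window $Q_i$, outside the two end cells. Write $Q_i=w\kappa_iT_iv_i$.
\item[(b)] No other filler of the block divides $P$ or a forbidden monomial of $w$.
\item[(c)] No window ending before the block covers $T_iv_i$. Moreover, $T_iv_i$ shares at most $k/10$ variables with the monomial $T_{i'}v_{i'}$ of each earlier accepted hit, of any candidate.
\end{itemize}
When we accept a hit, we call the block $B_i$ and add $T_iv_i$ to the list of $w$. A candidate \emph{dies} when a window, not contained in one of its own blocks $B_i$, has a far monomial divisible by one of its initial forbidden monomials, or has any monomial divisible by an added one.

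A candidate which is hit for every pattern and never dies satisfies the conclusion. Inside its own blocks, Points 1 and 2 and the statement about $T_iv_i$ follow from (a) and (b). The statement about $wv_i$ follows from Lemma~\ref{lem:separation}, since $wv_i$ has degree $\sigma-O(1)$ and meets both end cells of $Q_i$.

\emph{Deaths.} By (c), a monomial of degree $\sigma$ is divisible by at most two added monomials. So it kills at most $k+2$ candidates, and the windows ending in one block kill at most $n$. By Lemma~\ref{lem:cover}, given the first $t-2$ blocks, a monomial forbidden by then is covered by a window ending in block $t$ with probability $O(\rho)$.

Divide the blocks into $O(\Lambda)$ \emph{epochs} of length $\lfloor\epsilon/\rho\rfloor$, the last possibly shorter, where $\epsilon>0$ is a small constant. Suppose that $N\geq\sqrt L$ candidates are alive at the start of an epoch. Bound the deaths in its first block by $n$, and apply Lemma~\ref{lem:chernoff} separately to the remaining even and odd blocks. Except with probability $\exp(-L^{1/3})$, at most $N/2$ candidates die during the epoch through the monomials forbidden at its start.

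\emph{Hits.} Given the past, (a) and (b) hold for a given candidate with probability $\Omega(n^{-1000}\rho_0)$. Condition (c) removes a fraction $o(1)$ of this probability. Indeed, only $O(rn^{-900}M)$ earlier monomials are divisible by $T_i$, and $\deg v_i\geq k-199$, so its first part removes a fraction $O(rn^{-900}M\rho_0n^{200})$. Its second part removes at most $hL2^\sigma(2\sigma/n)^{k/20}$. So a block hits a given candidate with probability at least $n^{-1001}\rho$. By (b), it hits at most one candidate.

A candidate hit by block $t$ might be killed by a window which begins in block $t-1$ and ends in block $t$. By (b), whether this would happen is decided before block $t$, and it concerns at most $n$ candidates. We do not accept hits of these.

We devote the $i$-th epoch to the $i$-th pattern. If $N\geq\sqrt L$ candidates are alive at its start, we accept the first $N'=\lfloor n^{-1002}N\rfloor$ hits of distinct living candidates. At least $N/2-N'-n\geq N/4$ candidates are eligible at each block, so by Lemma~\ref{lem:chernoff} we do get $N'$ hits. At most $N'/2$ of these candidates die in the rest of the epoch. To see this, count the deaths in block $t$ of candidates hit up to block $t-2$ as before. A candidate hit in block $t-1$ dies in block $t$ with probability $O(\rho)$ given the first $t-1$ blocks, by (b) and Remark~\ref{rem:boundary}, so Lemma~\ref{lem:chernoff} applies to these deaths too. All exceptional probabilities are at most $\exp(-L^{1/3})$. At the end of the epoch we keep only the living candidates which were hit.

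Each of these at most $h$ epochs divides the number of candidates by at most $n^{1003}$, and each later epoch by at most $2$. As $Ln^{-O(1)}2^{-O(\Lambda)}\geq\sqrt L$, the estimates apply throughout, and some candidate survives.
\end{proof}

\paragraph{Finally, we compute the tangent space.}

\begin{claim}\label{claim:three}
If the conclusions of Lemmas~\ref{lem:separation} and~\ref{lem:test} hold, then $F$ satisfies {\rm(I3)}.
\end{claim}

Let $\varphi\colon I\to A$ be $S$-linear of degree $-j\leq0$. Put $G=F\circ\varphi$ on $I_{\sigma+j}$. For $j>0$ this is a functional on $S_{\sigma+j}$. For $j=0$ we extend it arbitrarily to $S_\sigma$. Thus
\[
G(gq)=F(\varphi(g)q)\qquad\text{for homogeneous } g\in I,\ q\in S \text{ with } \deg(gq)=\sigma+j .
\]
As $A$ is Gorenstein, $\varphi=0$ if and only if $G$ vanishes on $I_{\sigma+j}$. We may assume $j\leq2$. Indeed, if there are no nonzero maps of degree $-2$ and $j>2$, then $S_{j-2}\varphi=0$, and so $G$ vanishes on $S_{j-2}I_{\sigma+2}=S_{\sigma+j}$.

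Write $[m]p$ for the coefficient of a monomial $m$ in $p$. When we take coefficients of values of $\varphi$, we use a fixed linear lift of $\varphi$ to $S$. For a tag $T$ of $\fa$ and a linear form $\alpha\in\fa$, Lemma~\ref{lem:tags} lets us define $\theta_T(\alpha)\in S_{1-j}$ by
\[
\varphi(T\alpha)=T\,\theta_T(\alpha)+(\text{monomials not divisible by }T).
\]

Consider a situation with $\deg\kappa_i=a-j$, and take $w$ and $v_i$ from Lemma~\ref{lem:test}. By its Point 3, every $g\in I_k$ satisfies
\begin{equation}\label{eq:read}
\sum_{c\in\kappa_i}[wc]\varphi(g)=G(gT_iv_i).
\end{equation}
Suppose moreover that $g=w\sum_\nu\alpha_\nu g_\nu$, where the $\alpha_\nu\in\fa_i$ are linear and the $g_\nu$ involve no variable of $T_i$. Then $G(gT_iv_i)=\sum_\nu F(\varphi(T_i\alpha_\nu)g_\nu wv_i)$. Using Point 3 again, we get
\begin{equation}\label{eq:compare}
\sum_{c\in\kappa_i}[wc]\varphi(g)=\sum_{c\in\kappa_i}[c]\sum_\nu\theta_{T_i}(\alpha_\nu)g_\nu .
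\end{equation}

We also need some terminology. Given a window $Q$, call a window \emph{local} if it shares a cell with $Q$. We call the cells and monomials of local windows local too. Distinct local cells have no variable in common. The \emph{inner} cells of $Q$ are all but its first $\ell$ and last $\ell$ cells. Suppose that in a situation $P$ is a product of fillers of inner cells of $Q$. Then
\begin{itemize}
\item[($*$)] every monomial of $E$ which is not local is far, and a local monomial with variables among both the first $\ell$ and the last $\ell$ cells of $Q$ is divisible by $P$.
\end{itemize}
The first statement follows from Lemma~\ref{lem:separation}. The second holds because the window of such a monomial contains all inner cells of $Q$.

\begin{proof}[Proof of Claim~\ref{claim:three}]
\emph{Step 1: subtracting a derivation.}
If $j=2$, all $\theta_T$ vanish and we skip this step. Otherwise let $z$ denote a variable if $j=0$, and let $z=1$ if $j=1$.

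There is a squarefree $P$ of degree $\sigma$, avoiding any $O(1)$ given variables, for which all of $E$ is far. Indeed, there are at least $n^{1.7k}$ choices of $P$, we have $|E|\leq n^k$, and each monomial of $E$ excludes at most $2^\sigma n^\ell$ choices. We use such a $P$, with $m_0=1$ and $a=1$.

Let $x\neq z$, and let $T,T'$ be tags of $(x)$ coprime to $z$. Take $\cC=\{x\}$ and the patterns $((x),T,\{z\})$ and $((x),T',\{z\})$. Then $wx\in I$, and~\eqref{eq:compare} gives
\[
[z]\theta_T(x)=[wz]\varphi(wx)=[z]\theta_{T'}(x).
\]
Call this number $\theta_{x,z}$. Next let $x,y,z$ be distinct, and let $T$ be a tag of $(x-y)$ coprime to $z$. Take $\cC=\{x,y\}$ and three patterns with class $\{z\}$, for the ideals $(x)$, $(y)$ and $(x-y)$, the last one with tag $T$. Applying~\eqref{eq:compare} to $wx$, $wy$ and their difference gives $[z]\theta_T(x-y)=\theta_{x,z}-\theta_{y,z}$.

Subtract from $\varphi$ the derivation $\xi\colon x\mapsto\sum_{z\neq x}\theta_{x,z}z$. This changes $\theta_T(\alpha)$ by $-\xi(\alpha)$ plus a multiple of $\alpha$. So we may assume that, for $\alpha=x$ or $\alpha=x-y$ and every tag $T$ of $(\alpha)$,
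\begin{equation}\label{eq:normal}
[z]\theta_T(\alpha)=0\quad\text{whenever $z$ is coprime to $T$ and to the variables of $\alpha$.}
\end{equation}

\emph{Step 2: $G(m)=0$ for every monomial $m\notin E$.}
Note that $G$ vanishes on $I^2$. If $m$ has excess at least $400$, it has a divisor of excess $111$ and degree at most $222$, whose cofactor also has excess above $110$. Both lie in $I$, so $G(m)=0$. Assume from now on that the excess of $m$ is below $400$.

Suppose that $\deg\gcd(m,e)<\sigma-2\ell$ for all $e\in E$. Let $P$ be the product of the variables which divide $m$ exactly once, and take $m_0=m/P$, $a=0$, $\cC=\{1\}$ and no patterns. All of $E$ is far, so $w$ and $m/w$ lie in $I$, and again $G(m)=0$.

In the remaining case, fix a window $Q$ with a monomial whose common divisor with $m$ has degree at least $\sigma-2\ell$. There is a divisor $c$ of $m$, of degree $a\leq10$, which divides no local monomial. If a variable of $m$ lies in no local cell, take that variable. If the part of $m$ in the variables of some local cell is not covered by that cell, take this part, or a divisor of degree $10$ of it. Otherwise the cells met by $m$ do not lie in one local window, because $m\notin E$. Then two of them lie in no common local window: the two extreme ones, or a spare cell and a cell outside its leaf. Take one variable from each.

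Let $E'$ be the set of local monomials divisible by $m/c$. The monomial $m/c$ meets all but at most one cell of the window of such a monomial, so $|E'|=O(1)$. For $e\in E'$ put $c_e=ec/m$. It has degree $a-j$ and differs from $c$. So some variable $x$ has exponent $s\leq9$ in $c_e$ and a larger exponent in $c$. Choose variables $y_0,\ldots,y_s$ which occur neither in $m$ nor in a local cell, using different ones for different $e$. Put $S'=\CC[x,y_0,\ldots,y_s]$.

We form a situation. The set $\cC$ consists of $c$ and, for each $e\in E'$, the monomials of $(c/x^{s+1})S'_{s+1}$. For each $e\in E'$, each $\alpha\in\{y_i,\,x-y_i\ |\ 0\leq i\leq s\}$ and each class modulo $(\alpha)$ contained in $(c_e/x^s)S'_s$, we take a pattern with this ideal and class, with a tag coprime to $\cC$ and to the class. No element of $\cC$ lies in one of these classes. For the same $e$, the degrees in the variables of $S'$ differ. For different $e$, equality would force the absence of all $y_i$, and hence $c=c_e$.

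Let $P$ be the product of the fillers of inner cells of $Q$ which divide $m$ exactly once and occur neither in $\cC$ nor in a pattern. Its degree is at least $\sigma-20\ell-O(1)$. Let $m_0=m/(cP)$ and take $w$ from Lemma~\ref{lem:test}. No element of $\cC$ divides a local monomial, so $w\cC\subset I$ by ($*$) and Point 2. By ($*$) and Point 1, the multiples of $m/(wc)$ in $E$ are exactly the elements of $E'$. Therefore
\[
G(m)=\sum_{e\in E'}[wc_e]\varphi(wc).
\]

Fix $e\in E'$. Expanding $x^{s+1}=\prod_i((x-y_i)+y_i)$ writes $wc$ as a sum of elements
\[
g=w\,(c/x^{s+1})\,\alpha_0\cdots\alpha_s\in I_k,\qquad\alpha_i\in\{y_i,\,x-y_i\}.
\]
Let $w(c_e/x^s)\,p$, with $p\in S'_s$, be the part of $\varphi(g)$ formed by the monomials of $w(c_e/x^s)S'_s$. Apply~\eqref{eq:compare} to the classes modulo $(\alpha_i)$. By~\eqref{eq:normal}, the only terms of $\theta_T(\alpha_i)$ which could contribute to the right-hand side are multiples of the variables of $\alpha_i$. These give monomials of degree at least $s+1$ in the variables of $S'$, so they do not contribute either. Hence $p$ is divisible by $\alpha_i$. This holds for $s+1$ pairwise non-proportional linear forms, so $p=0$. In particular $[wc_e]\varphi(g)=0$. Summing over $g$ and $e$ gives $G(m)=0$.

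For $j=1,2$ this proves the Claim. From now on $j=0$.

\emph{Step 3: the values of $G$ on $E$.}
Let $T$ be a tag of $\fa_\Sigma$. As $\theta_T$ is linear, there is a function $\delta_T\colon\Sigma\to\CC$ such that
$\sum_{z\in\Sigma}[z]\theta_T(x-y)=\delta_T(x)-\delta_T(y)$ for $x,y\in\Sigma$. We extend it additively to monomials in $\Sigma$.

Call $e,e'\in E$ \emph{adjacent} if $e=mb$ and $e'=mb'$, where $m$ is a product of monomials of $r-1$ cells common to their windows, and $b\neq b'$ are monomials of the remaining cell of each window. The two windows may coincide. Adjacency makes $E$ a connected graph.

For such a pair, let $z,z'$ be variables of $m$ from the first and the last of the $r-1$ cells. Let $\Sigma$ be a set of at most $18$ variables which contains those of $bb'$, and let $T$ be a tag of $\fa_\Sigma$. Assume that neither $\Sigma$ nor $T$ involves $z$ or $z'$; such $\Sigma$ and $T$ exist. We show that
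\begin{equation}\label{eq:edge}
G(e)-G(e')=\delta_T(b)-\delta_T(b').
\end{equation}

Let $Q$ be the window of $e$. Take $a=11$ and $\cC=\{zz'b,\,zz'b'\}$, and let $\kappa\supset\cC$ be the class of $zz'b$ modulo $\fa_\Sigma$. Let $\cC'\supset\cC$ be the set of monomials $c$ such that $c\,m/(zz')$ is a local monomial. As before, it has $O(1)$ elements. Take $(\fa_\Sigma,T,\kappa)$ as the first pattern. For each $c\in(\kappa\cup\cC')\setminus\cC$ take a further pattern with class $\{c\}$, an ideal $(y)$ with $y\nmid c$, and a tag coprime to $c$ and $\cC$. Let $P$ be the product of the fillers of inner cells of $Q$ which divide $m$ and occur in no pattern. Let $m_0=m/(zz'P)$, take $w$ from Lemma~\ref{lem:test}, and put
\[
g=wzz'(b-b').
\]

We check that $g\in I$. A local multiple of $wzz'b$ lies in $Q$, and replacing $b$ by $b'$ gives a monomial of the window of $e'$. Any other multiple of $wzz'b$ in $E$ lies in a window inside $B_1$. There $b$ and $b'$ both belong to the wide cell, so the replacement stays in the window. The same holds with $b$ and $b'$ exchanged, so $F(gS)=0$.

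For $c\in(\kappa\cup\cC')\setminus\cC$, Formula~\eqref{eq:read} gives $[wc]\varphi(g)=G(gT_iv_i)$. This is zero by Step 2, because by Point 3 neither monomial of $gT_iv_i$ lies in $E$. By ($*$) and Point 1, the multiples of $u=m/(wzz')$ in $E$ are the $wcu$ with $c\in\cC'$. Hence
\[
G(e)-G(e')=G(gu)=\sum_{c\in\cC'}[wc]\varphi(g)=\sum_{c\in\kappa}[wc]\varphi(g).
\]
Replacing one variable at a time, write $b-b'$ as a sum of terms $(x-y)q$, with $x,y\in\Sigma$ and $q$ a monomial in $\Sigma$. Then~\eqref{eq:compare} shows that the last sum is $\delta_T(b)-\delta_T(b')$. This proves~\eqref{eq:edge}.

The difference $\delta_T(x)-\delta_T(y)$ does not depend on the choice of $\Sigma\supset\{x,y\}$ and $T$. Indeed, given two choices, take a block whose pattern has ideal $(x-y)$ and the class of $x^9$. Choose a central window in it whose end cells avoid the $O(1)$ variables of both choices. It contains adjacent monomials $mx^9$ and $mx^8y$, and~\eqref{eq:edge} applies to them with both choices. As any three variables lie in a common $\Sigma$, these differences come from a single function $\delta$ on all variables.

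By~\eqref{eq:edge} and connectedness, $G(e)-\delta(e)$ is constant on $E$. Together with Step 2, this says that $G$ differs from $F\circ\xi'$ by a multiple of $F$, where $\xi'$ is the derivation $x\mapsto\delta(x)x$. So $\varphi$ is induced by $\xi'$.
\end{proof}

It remains to put the three Claims together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
1. By Claims~\ref{claim:one}, \ref{claim:two} and~\ref{claim:three}, the form $F$ is isolated with high probability. By Proposition~\ref{prop:criterion}, $\ZZ_F$ is then a connected component. It is open and contains no reduced scheme, so it contains no smoothable one.

2. We can fix the cells so that there are $K\geq M/2$ distinct leaves and at least half of the $2^K$ outcomes of the coins give isolated forms. Two forms give the same component only if they lie in one $\GL_n$-orbit. By Lemma~\ref{lem:bezout}, with $U$ the set of all monomials and $R=K$, an orbit contains at most $e^{n^3}$ of our forms. The degrees of their apolar algebras lie between $N_k$ and $3N_k$. So for one such degree $d$ we get at least $2^{M/3}$ components. Finally
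\[
M\geq\frac{n^k/k!}{r\binom{\sigma}{k}}\geq\frac{N_k}{r\,2^{\sigma+1}}=d^{1-o(1)} .
\]

3. Define $\ZZ_F$ for $\mathbb{P}^n$ by the same condition. The Gorenstein locus of $\mathbb{P}^n$ is covered by the Gorenstein loci of complements of hyperplanes, and $\ZZ_F$ meets each of them in an open and closed subset. These subsets are connected and pairwise intersect, so $\ZZ_F$ is a connected component.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cactus}]
By~\cite[Theorem~1.5]{BB}, the set $\mathfrak{K}_d\setminus\mathfrak{K}_{d-1}$ is the locus where the $i$-th catalecticant has rank exactly $d$, for any $d\leq i\leq D-d$. By~\cite[Theorem~1.6, Lemma~2.3]{BB}, a form $p$ in this set lies in the span of a unique subscheme of degree $d$. This subscheme is Gorenstein, and its ideal agrees with $\Ann(p)$ in degree $d$. As $\Ann(p)_d$ has constant codimension, we get a continuous map to the Gorenstein locus of $\mathbb{P}^n$. It is surjective, since a general point of the span of a Gorenstein scheme lies in the span of no proper subscheme. The target is disconnected by Theorem~\ref{thm:main}.
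\end{proof}

\begin{remark}
We have not estimated how large $n$ must be, and for a given $n$ the construction yields only finitely many degrees $d$. We do not know whether the Gorenstein locus can be disconnected for small $n\geq4$, for instance on $\mathbb{A}^4$ or $\mathbb{A}^6$, or whether for a fixed $n$ it can be disconnected for infinitely many $d$.
\end{remark}

\small
\begin{thebibliography}{99}
\bibitem{Fr} D.~Freedman, \emph{Another note on the Borel--Cantelli lemma and the strong law, with the Poisson approximation as a by-product}, Ann. Probab. 1 (1973).
\end{thebibliography}

\end{document}
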